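# Sampling Coulomb Gases in Nearly Linear Time by Lazy Potential Updates

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a nearly linear time sampler for Coulomb gases on $N$ arbitrary sites in an arbitrary external field. It applies in the plane for every inverse temperature $\beta\le 2$, and in three dimensions for $\beta\le1$ in units of the smallest distance between sites. The best bound we know of for this class of models is quadratic. The main step shows that the heat-bath chain can be simulated exactly at polylogarithmic amortized cost, although every move changes the weight of every site. We keep an outdated approximation of the potential on a tree, correct it by rejection, and charge all updates to the electrostatic energy of the displaced particles. As applications, we sample the continuum planar Coulomb gas with a general confining potential in nearly linear time, and we solve polynomial least squares problems with arbitrary complex nodes in almost linear time.

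## 1. Introduction

Coulomb gases are basic models for plasmas, disordered insulators and the spectra of random matrices. Much of what is believed about them comes from simulation. Simulation is expensive because all pairs of particles interact, and the interaction decays too slowly to be truncated. This article asks whether a provably accurate sample can be produced in about the time needed to read the input.

**Simulating Coulomb systems.** Monte Carlo methods for a gas of $n$ particles on $N$ sites face one of two difficulties. A Metropolis move can be evaluated in logarithmic time by multipole-type methods (Saunders et al., 2021; Gao et al., 2026), and gradient-based moves are effective in practice (Chafaï and Ferré, 2019), but these works do not bound the number of moves required. Heat-bath and rejection-free methods choose among all destinations according to their current weights. Updating those weights costs order $N$ per move in the fastest implementations (Saunders et al., 2020; Viand et al., 2026). The planar gas at $\beta=2$ is determinantal and can be sampled in time $\widetilde O(Nn^{\omega-1})$, where $\omega$ is the matrix multiplication exponent (Anari, Liu and Vuong, 2022). Lachièze-Rey (2025, Section 6.2) discusses the lack of fast methods.

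**Log-concave polynomials.** The heat-bath chain of a strongly log-concave distribution on $n$-sets mixes in $\widetilde O(n)$ steps (Cryan, Guo and Mousa, 2021). Anari et al. (2019) show that this class contains the powers $\alpha\in[0,1]$ of determinantal distributions, and hence planar gases with $\beta\le2$. This gives total time $\widetilde O(Nn)$, which is quadratic at fixed density. For spanning trees, Anari et al. (2021) reach nearly linear time by implementing each step with a dynamic tree. In their setting the weights of the elements do not change.

**Our contribution.** We prove four results.

1. At any fixed temperature, after $\widetilde O(N)$ work to produce a starting point, $T$ steps of the heat-bath chain can be simulated exactly in expected time $\widetilde O(N+T)$ (Theorem 1).
2. In the temperature ranges stated in the abstract, the gas can be sampled in expected time $\widetilde O(N)$, for arbitrary sites and fields (Theorem 2).
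3. The continuum planar gas with $\beta\le2$ and any $C^2$ confining potential can be sampled in expected time $\widetilde O(n)$ (Theorem 3).
4. Weighted polynomial least squares of any degree at $N$ complex nodes can be solved in expected time $N^{1+o(1)}$ (Theorem 4).

These bounds suppress polylogarithmic factors in the accuracy, the spread of the sites and the size of the field.

**Related techniques.** We evaluate potentials with a standard tree code (Barnes and Hut, 1986; Greengard and Rokhlin, 1987). Checking for large changes over dyadic time blocks is a device from robust interior point methods (van den Brand et al., 2020; Dong, Lee and Ye, 2021). There the change over a block is bounded by the triangle inequality, which is too weak here. Our new ingredients are two estimates: the number of large changes is controlled by an electrostatic energy, and along the chain this energy grows on average only linearly in the length of the block. Other sources are credited where they are used.

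**Article outline.** Section 2 constructs the lazy approximation of the potential. Section 3 gives the sampler and its cost. Section 4 treats the continuum gas and least squares. The supplement contains the implementation (Section S1) and the remaining proofs (Sections S2–S4).

## 2. Tree-based Approximations of the Potential

### 2.1. The model and its energy

Let $x_1,\dots,x_N\in\mathbb R^d$ be sites carrying external fields $v_1,\dots,v_N\in\mathbb R$. Put $g(x)=-\log|x|$ if $d=2$ and $g(x)=1/|x|$ if $d=3$. The Coulomb gas is the distribution on $n$-subsets of $\{1,\dots,N\}$ given by
$$
\pi(S)\propto e^{-H(S)},\qquad H(S)=\sum_{i\in S}v_i+\beta\sum_{\{i,j\}\subset S}g(x_i-x_j).
$$

**Assumption 1.** *We have $d\in\{2,3\}$, $1\le n<N$, $|v_i|\le W$, and $1\le|x_i-x_j|\le\Delta$ for $i\ne j$. Also $0<\beta\le\bar\beta$, where $\bar\beta\ge2$ is any fixed constant.*

In the plane the unit separation is only a normalization, since rescaling the sites leaves $\pi$ unchanged.

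We charge unit cost for real arithmetic, comparisons, rounding, $\exp$, $\log$ and uniform random variates. The notation $\widetilde O$ hides a fixed power of $\log(2N\Delta(W+2))$. It also hides powers of the logarithms of the number of steps and of inverse accuracy parameters, when these are present.

It is convenient to spread each charge over a sphere of radius $1/2$. Let $G(x)=g(x)$ for $|x|\ge1/2$, and extend $G$ continuously by a constant on $|x|<1/2$. For $y\in\mathbb R^N$ and a set $A$, define
$$
U_y(x)=\sum_j y_jG(x-x_j),\qquad \mathcal E(y)=\sum_i y_iU_y(x_i),\qquad \phi_A(i)=v_i+\beta U_{1_A}(x_i).
$$
We call $y$ *neutral* if its entries sum to zero. Write $\gamma=2+\log\Delta$. The next lemma collects classical facts, and its proof is in Section S2.

**Lemma 1.**

(i) *For neutral $y$, $\mathcal E(y)=c_d^{-1}\int|\nabla U_y|^2\ge0$, where $c_2=2\pi$ and $c_3=4\pi$. Also $\mathcal E(1_{\{a\}}-1_{\{b\}})\le2\gamma$ for all $a,b$.*

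(ii) *If $b\notin A$, then $H(A\cup\{b\})=H(A)+\phi_A(b)$.*

(iii) *If $|S'|=|S|$ and $y=1_{S'}-1_S$, then $H(S')-H(S)=\sum_iy_i\phi_S(i)+\frac\beta2\mathcal E(y)$.*

### 2.2. Locating large changes

Enclose the sites in a cube of side $2^{D-1}$, with $D=O(\log 2\Delta)$, and subdivide it dyadically down to side $1/2$. The cubes that contain a site are called *cells*. They form a tree of depth $D$, and each leaf contains exactly one site.

Fix a site $c_Q$ in each cell $Q$. If $Q$ has parent $Q^+$, its *offset* is
$$
o_Q(y)=U_y(c_Q)-U_y(c_{Q^+}).
$$
Offsets are linear in $y$, and they telescope over the non-root cells containing a site:
$$
U_y(x_i)=U_y(c_{\rm root})+\sum_{Q\ni x_i}o_Q(y).\tag{2.1}
$$

**Lemma 2.** *Let $y\in\{-1,0,1\}^N$. After $\widetilde O(N)$ preprocessing that does not depend on $y$, the following hold.*

(i) *We can change an entry of $y$, or evaluate $U_y(x)$ at any $x$ to within $\delta$, in time $\widetilde O(1)$.*

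(ii) *Given the nonzero entries of a neutral $y$ and $\eta>0$, we can list a set of cells that includes every $Q$ with $|o_Q(y)|>\eta$, in time $\widetilde O\big(1+\|y\|_1+\mathcal E(y)/\eta^2\big)$.*

### 2.3. Exact draws from outdated offsets

Let $A_0,\dots,A_{T-1}$ be sets of size $n-1$, revealed one at a time, with $|A_{t+1}\setminus A_t|\le1$. They may depend on earlier outputs of the algorithm. Put $J=\lceil\log_2T\rceil$ and fix an integer shift $\sigma$. A *block* is an interval $[t,t+k]\subset[0,T-1]$ such that $k\in\{1,2,4,\dots,2^J\}$ divides $t+\sigma$.

We store approximate offsets and recompute one only when Lemma 2 flags it at the end of a block. The stored offsets define a proposal, and a rejection step removes its error.

**Lemma 3.** *There is an algorithm that, on receiving $A_t$, returns $b\notin A_t$ with conditional probability exactly proportional to $e^{-\phi_{A_t}(b)}$, given the past. Its total expected cost is*
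$$
\widetilde O\Big(N+T+\beta^2\sum_{\text{blocks }[t,t+k]}\mathrm E\,\mathcal E(1_{A_{t+k}}-1_{A_t})\Big).
$$

Lemmas 2 and 3 are proved in Section S1.

## 3. Sampling Methodology

### 3.1. The heat-bath chain

From $S_t$, the chain deletes a uniformly chosen $a_t\in S_t$ to obtain $A_t$. It then adds $b\notin A_t$ with probability proportional to $\pi(A_t\cup\{b\})$. By Lemma 1(ii), this is the draw provided by Lemma 3.

It remains to bound the energies in that lemma. In the plane, $k$ moves can create energy of order $k^2$, which would give a quadratic total cost. This does happen when the chain carries many particles in the same direction. However, such transport lowers $H$, and so it cannot continue for long.

To make this precise, define
$$
\lambda_S=\min_{b\notin S}\phi_S(b),\qquad R(S)=\frac1n\sum_{a\in S}\big(\phi_S(a)-\lambda_S\big)_+.
$$
Let $H_{\min}$ be the minimum of $H$ over $n$-sets, and put
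$$
h_t=\mathrm E\,H(S_t)-H_{\min},\qquad r_t=\mathrm E\,R(S_t),\qquad c_*=\log N+\bar\beta\gamma .
$$

**Lemma 4.** *For every initial distribution and all $t\ge0$, $k\ge1$,*

(i) $h_t\le nr_t$.

(ii) $h_{t+1}\le h_t-r_t+c_*$.

(iii) $\frac\beta2\,\mathrm E\,\mathcal E(1_{S_{t+k}}-1_{S_t})\le kr_t+h_{t+k}-h_t$.

The quantity $r_t$ that bounds the work in (iii) is the same one that is dissipated in (ii). This gives our first main result.

**Theorem 1.** *Suppose that Assumption 1 holds.*

(i) *From any initial distribution, $T$ steps of the heat-bath chain can be simulated exactly in expected time $\widetilde O(N+T+h_0)$.*

(ii) *A random $S_0$ with $h_0\le4nc_*$ can be generated in expected time $\widetilde O(N)$.*

The proofs are in Section S2. The theorem assumes neither stationarity nor rapid mixing.

### 3.2. Mixing and total cost

A distribution on $n$-sets is *strongly log-concave* if its generating polynomial and all nonzero partial derivatives of that polynomial are log-concave on the positive orthant.

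**Lemma 5.** *Under Assumption 1, $\pi$ is strongly log-concave if $d=2$ and $\beta\le2$, or if $d=3$ and $\beta\le1$.*

The planar case is contained in Anari et al. (2019). Our proof uses the fact that a pair interaction matrix with one positive eigenvalue generates a strongly log-concave polynomial. That principle appears in Lee, Oh and Seo (2025), and Guo, Spielman and Zhang (2026) apply it to the mixing of spin systems.

**Theorem 2.** *Suppose that Assumption 1 holds, with $\beta\le2$ if $d=2$ and $\beta\le1$ if $d=3$. Then a sample within total variation distance $\varepsilon$ of $\pi$ can be generated in expected time $\widetilde O(N)$.*

Both proofs are in Section S2. In three dimensions the condition says that the Coulomb energy of a closest pair is at most the thermal energy. The theorem then covers the Coulomb glass of Efros and Shklovskii (1975) for every realization of the disorder, although the total interaction strength at a site of a cubic lattice grows like $N^{2/3}$.

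## 4. Applications

### 4.1. The continuum planar gas

The two-dimensional one-component plasma has density on $\mathbb C^n$ proportional to
$$
\prod_{i<j}|z_i-z_j|^\beta\prod_{i=1}^ne^{-nV(z_i)}.\tag{4.1}
$$

**Assumption 2.** *We have $0<\beta\le2$, $V\in C^2(\mathbb C)$ and $\liminf_{|z|\to\infty}V(z)/\log|z|>\beta$. Evaluating $V$ has unit cost.*

**Theorem 3.** *Fix $\beta$ and $V$ satisfying Assumption 2. For all sufficiently large $n$ and all $\varepsilon\in[e^{-n},1/2]$, a sample within total variation distance $\varepsilon$ of (4.1) can be generated in expected time $O\big(n\log^{O(1)}(n/\varepsilon)\big)$.*

No convexity or symmetry of $V$ is needed, and the support of the equilibrium measure may be disconnected.

Accuracy in total variation calls for a grid that is too fine to list. We therefore use the domain sparsification chain analyzed by Anari, Liu and Vuong (2022), which repeatedly adds random sites to the current configuration and resamples within the enlarged set. Their analysis bounds inclusion probabilities through the strong Rayleigh property. We bound them by local estimates for weighted polynomials, in the spirit of Ameur and Romero (2023) and Thoma (2024). The proof is in Section S3.

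### 4.2. Least squares with complex nodes

Let $z_1,\dots,z_N\in\mathbb C$ be distinct nodes, scaled so that $1\le|z_i-z_j|\le\Delta$. Let $w_i\in\mathbb C$ be multipliers with $\big|\log|w_i|\big|\le W$, let $b\in\mathbb C^N$, and let $1\le n\le N$. The problem is to minimize $\sum_i|w_ip(z_i)-b_i|^2$ over polynomials of degree less than $n$. Write $y(p)=(w_ip(z_i))_i$, and let $\Pi$ be the orthogonal projection onto the space of these vectors.

Superfast solvers are available for special geometries, such as nodes on a circle (Wilber, Epperly and Barnett, 2024). For general nodes, sketching leaves a dense problem with $n$ unknowns (Avron, Sindhwani and Woodruff, 2013; Meyer et al., 2022). Hierarchical solvers for planar kernel matrices have a cost of order $N+n^{3/2}$ under assumptions on block ranks (Ho and Greengard, 2014).

**Theorem 4.** *For $\varepsilon\in(0,1/2]$, a polynomial $p$ of degree less than $n$ with $\mathrm E\|y(p)-\Pi b\|^2\le\varepsilon\|\Pi b\|^2$ can be computed in expected time*
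$$
N\,e^{O(\sqrt{\log N\log\log N})}\,\log^{O(1)}\!\big(2\Delta(W+2)\big)\,\log(1/\varepsilon).
$$

The bound does not involve the condition number of the Vandermonde matrix. The algorithm lowers the degree by prescribing roots drawn from a Coulomb gas, subsamples the nodes, and recurses.

The first operation is a determinantal block step, as in Mutný, Dereziński and Krause (2020) and Dereziński and Yang (2024). Alternating elimination with sparsification follows the pattern of Laplacian solvers (Spielman and Teng, 2014). Here both operations preserve the form of the problem, and Theorem 2 makes both cheap. The proof is in Section S4.

## 5. Conclusions and Future Research

Long-range interactions add only a polylogarithmic amortized cost to the heat-bath chain of a Coulomb gas. Where the gas is strongly log-concave, this gives a sampler whose cost is the input size up to logarithmic factors.

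Our results count exact arithmetic operations. We have not optimized the logarithms or analyzed rounding errors, and a numerically stable version of Theorem 4 would be useful. Because Theorem 1 holds at every fixed temperature, any nearly linear mixing bound for colder gases would extend Theorem 2 at once. Our amortization uses the uniform choice of the deleted particle, so it does not directly cover rejection-free hopping dynamics.

---

# Supplement

## S1. Construction of the lazy approximation

Write $m_Q$ for the center of a cell and $\ell_Q\ge1/2$ for its side. Every point of $Q$ is within distance $\ell_Q$ of $m_Q$. We say that $x$ is *near* $Q$ if $|x-m_Q|<8\ell_Q$. A point is near $O(1)$ cells at each level, and a point near $Q$ is also near $Q^+$.

Suppose that $\ell\ge1/2$, $|w|\ge8\ell$ and $|u|\le\ell$. Then $G(w+u)=g(w+u)$ differs from its degree $p$ Taylor polynomial in $u$ by at most $2^{-p}$. This follows from the logarithmic series when $d=2$ and from the Legendre series when $d=3$. The coefficients can be computed in $p^{O(1)}$ operations. For $0<\delta<1$ we take $p=\lceil\log_2(N/\delta)\rceil$.

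### Proof of Lemma 2

*Part (i).* Each cell stores the moments $\sum_{x_j\in Q}y_j(x_j-m_Q)^\alpha$ for $|\alpha|\le p$. Changing one entry affects $D+1$ cells.

To evaluate $U_y(x)$, descend from the root through the cells that $x$ is near. When a cell is reached that $x$ is not near, use its moments and the Taylor polynomial. Evaluate near leaves directly. This visits $O(D)$ cells, and the error is at most $N2^{-p}\le\delta$.

*Part (ii).* Take $\delta=\min(\eta/32,1/N)$. Insert $y$ into an empty copy of the structure in (i), and remove it when finished. Call a cell *charged* if some $x_j$ with $y_j\ne0$ is near it. There are $O(D\|y\|_1)$ charged cells, and descents from the root find them all.

For an uncharged cell $Q$, evaluate $U_y$ to within $\delta$ on a grid in $Q$ of spacing $\ell_Q/(12p^2)$. Call $Q$ *quiet* if the computed values have range at most $\eta/8$. The search starts at the root and stops at quiet cells. At every other cell it lists and visits the children.

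We first check correctness. Let $Q$ be quiet, and let $u_0$ be one of its computed values. On $Q$, the function $U_y$ is within $\delta$ of a polynomial $P$ of degree $p$. Markov's inequality for polynomials bounds each partial derivative of $P$ by $(2p^2/\ell_Q)\sup_Q|P-u_0|$. By the choice of spacing,
$$
\sup_Q|P-u_0|\le2\max_{\rm grid}|P-u_0|\le\eta/4+4\delta .
$$
The oscillation of $U_y$ on $Q$ is therefore at most $\eta/2+10\delta\le\eta$. An unlisted non-root cell has a quiet proper ancestor, and this ancestor contains both points that define its offset. That offset is thus at most $\eta$ in absolute value.

For the cost, let $Q$ be neither charged nor quiet. The oscillation of $U_y$ on $Q$ is at least $\eta/8-2\delta\ge\eta/16$. Hence $|\nabla U_y(x)|\ge\eta/(32\ell_Q)$ at some $x\in Q$. The function $U_y$ is harmonic on the ball $B(m_Q,2\ell_Q)\supset B(x,\ell_Q)$, so $|\nabla U_y|^2$ is subharmonic there. The mean value inequality gives
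$$
\int_{B(m_Q,2\ell_Q)}|\nabla U_y|^2\ge c\,\eta^2\ell_Q^{d-2}\ge c\,\eta^2/2
$$
for an absolute constant $c>0$. At each level these balls have bounded overlap. By Lemma 1(i), there are $O(D\mathcal E(y)/\eta^2)$ such cells. Each cell has at most eight children, and each visit costs $\widetilde O(1)$. ∎

### Proof of Lemma 3

Take $\eta=1/(4\beta D(J+1))$ and $\delta=\min(\eta/32,1/N)$. Maintain $1_{A_t}$ in the structure of Lemma 2(i). To *refresh* a cell is to compute its current offset to within $2\delta$ and store the result as $\tilde o_Q$.

Refresh all non-root cells at time $0$. At the end of each block $[t,t+k]$, before making the draw, apply Lemma 2(ii) to $1_{A_{t+k}}-1_{A_t}$ and refresh the listed cells. This vector has at most $2k$ nonzero entries, which can be read from the record of moves. The block lengths sum to at most $(J+1)T$, so the searches and refreshes have the claimed cost.

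Suppose that at time $t$ the cell $Q$ was last refreshed at time $t_0$. The interval $[t_0,t]$ is a concatenation of at most $2(J+1)$ blocks. None of them caused a refresh of $Q$, so
$$
|\tilde o_Q-o_Q(1_{A_t})|\le2(J+1)\eta+2\delta .
$$
Put
$$
\psi(b)=\phi_{A_t}(b)-\beta U_{1_{A_t}}(c_{\rm root}),\qquad \tilde\psi(b)=v_b+\beta\sum_{Q\ni x_b}\tilde o_Q .
$$
By (2.1) and the choice of $\eta$, we have $|\psi(b)-\tilde\psi(b)|\le1$ for all $b$.

Give the leaf containing $x_b$ the weight $e^{-v_b}1\{b\notin A_t\}$. Give each internal cell the weight $\sum_{Q'}e^{-\beta\tilde o_{Q'}}\,\mathrm{weight}(Q')$, summed over its children. A refresh or a move changes $O(D)$ weights. A random descent according to these summands proposes $b\notin A_t$ with probability proportional to $e^{-\tilde\psi(b)}$.

Accept the proposal with probability $\exp(\tilde\psi(b)-\psi(b)-1)\in[e^{-2},1]$, and otherwise repeat. The accepted site has exactly the required law, and the expected number of trials is at most $e^2$.

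The acceptance test is decided exactly by a squeeze (Devroye, 1986). Compute the exponent to within $2\beta\delta$ and compare it with the logarithm of a uniform variate. The comparison is inconclusive with probability at most $4\beta\delta=O(1/N)$. In that case evaluate $\psi(b)$ by direct summation, in time $O(N)$. Each trial therefore has expected cost $\widetilde O(1)$. ∎

## S2. Proofs for Sections 2 and 3

### Proof of Lemma 1

Let $\mu_j$ be the uniform probability measure on the sphere of radius $1/2$ about $x_j$. By Newton's theorem its potential is $G(\cdot-x_j)$, so $-\nabla^2U_y=c_d\sum_jy_j\mu_j$. The balls have disjoint interiors, and the mean value property gives $\int G(x-x_i)\,d\mu_j(x)=G(x_i-x_j)$. This also holds for $i=j$.

For neutral $y$ we have $U_y=O(|x|^{-1})$ and $\nabla U_y=O(|x|^{-2})$ at infinity. Integration by parts now gives the identity in (i). The energy of a pair is $2(G(0)-G(x_a-x_b))\le2\gamma$.

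Part (ii) is the definition of $H$. Part (iii) follows by expanding
$$
H(S)=\sum_{i\in S}v_i+\tfrac\beta2\mathcal E(1_S)-\tfrac\beta2|S|G(0).\qquad∎
$$

### Proof of Lemma 4

If $|S'|=|S|$, the sets $S\setminus S'$ and $S'\setminus S$ have equal size, and $\phi_S\ge\lambda_S$ on the latter. Lemma 1(iii) therefore gives
$$
H(S)-H(S')+\tfrac\beta2\mathcal E(1_{S'}-1_S)\le\sum_{a\in S\setminus S'}(\phi_S(a)-\lambda_S)_+.\tag{S1}
$$
Taking $S'$ to be a minimizer of $H$ and using $\mathcal E\ge0$ proves (i).

For (iii), take $S=S_t$ and $S'=S_{t+k}$. An element of $S_t$ can be missing from $S_{t+k}$ only if it was chosen for deletion in one of the $k$ steps. Given $S_t$, this has probability at most $k/n$. The right side of (S1) thus has conditional expectation at most $kR(S_t)$.

For (ii), condition on $S_t=S$ and $a_t=a$. For a Gibbs distribution on at most $N$ states, the mean energy is the entropy minus the logarithm of the partition function. It therefore exceeds the smallest energy by at most $\log N$.

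One available state is $S$ itself. Another moves $a$ to a vacancy attaining $\lambda_S$, and by Lemma 1 it has energy at most $H(S)-\phi_S(a)+\lambda_S+\beta\gamma$. Hence
$$
\mathrm E[H(S_{t+1})\mid S_t=S,\,a_t=a]\le H(S)-(\phi_S(a)-\lambda_S)_++c_* .
$$
Averaging over $a$ and $S$ proves (ii). ∎

### Proof of Theorem 1

*Part (i).* Choose $\sigma$ uniformly from $\{0,\dots,2^J-1\}$ and run the chain using Lemma 3. The draws are exact for every $\sigma$, so the trajectory is independent of $\sigma$.

Put $\bar h=h_0+c_*T$. Since $h_t\ge0$ and $r_t\ge0$, Lemma 4(ii) gives
$$
\sum_{t<T}r_t\le\bar h,\qquad\max_{t\le T}h_t\le\bar h .
$$
Fix a block length $k$. Each interval $[t,t+k]\subset[0,T-1]$ is a block with probability $1/k$. By independence and Lemma 4(iii),
$$
\frac\beta2\,\mathrm E\sum_{\text{blocks of length }k}\mathcal E(1_{S_{t+k}}-1_{S_t})
\le\frac1k\sum_{t=0}^{T-1-k}\big(kr_t+h_{t+k}-h_t\big)\le2\bar h .
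$$
The last step holds because at most $k$ positive terms $h_s$ survive the telescoping.

Since $\mathcal E$ is a positive semidefinite form on neutral vectors,
$$
\mathcal E(1_{A_{t+k}}-1_{A_t})\le2\mathcal E(1_{S_{t+k}}-1_{S_t})+4\gamma .
$$
There are $J+1$ lengths and at most $2T$ blocks. As $\beta^2\le\bar\beta\beta$, the cost in Lemma 3 is $\widetilde O(N+T+h_0)$.

*Part (ii).* We anneal. For $j\ge0$, the function $2^{-j}H$ is the energy of a gas that satisfies Assumption 1. Also
$$
\max H-H_{\min}\le2NW+\bar\beta\gamma N^2,\tag{S2}
$$
so $2^{-j_0}(\max H-H_{\min})\le1$ for some $j_0=\widetilde O(1)$. Start from any set. For $j=j_0,\dots,1$ in turn, run $2n$ steps of the chain for $2^{-j}H$.

Lemma 4(i) and (ii) give $h_{t+1}\le(1-1/n)h_t+c_*$ within each stage. A stage that starts with expected excess energy at most $4nc_*$ therefore ends with at most $4e^{-2}nc_*+nc_*\le2nc_*$. Passing to the next energy function doubles this. The bound $4nc_*$ thus holds at the start of every stage, and finally for $H$ itself. By part (i), each stage costs $\widetilde O(N)$. ∎

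### Proof of Lemma 5

The case $n=1$ is trivial. For $n\ge2$ we use a criterion of Brändén and Huh (2020). A multiaffine homogeneous polynomial of degree $n$, with a positive coefficient for every $n$-set, is strongly log-concave if every derivative of order $n-2$ has a Hessian with at most one positive eigenvalue.

Let $M_{ij}=e^{-\beta g(x_i-x_j)}$ for $i\ne j$, and $M_{ii}=0$. Differentiate the generating polynomial of $\pi$ in the variables of an $(n-2)$-set $I$. The Hessian is a positive multiple of
$$
\big(e^{-\phi_I(i)}M_{ij}e^{-\phi_I(j)}\big)_{i,j\notin I}.
$$
It is therefore enough to show that $y^{\mathsf T}My\le0$ for all neutral $y$. When $d=2$ we have $M_{ij}=|x_i-x_j|^\beta$, and for $\beta\le2$ this is Schoenberg's classical inequality.

Let $d=3$ and $\beta\le1$. For $r\ge1$, write $u=\beta/r$ and set
$$
\chi(r)=\frac{d}{dr}\big[r(1-e^{-\beta/r})\big]=1-(1+u)e^{-u}.
$$
Its derivative $\chi'(r)=-u^3e^{-u}/\beta$ is negative, and it increases with $r$ because $u\le1$. On $[0,1]$ define $\chi(r)=\chi(1)+2\beta e^{-\beta}(1-r)$. This slope is at most $\chi'(1+)=-\beta^2e^{-\beta}$. So $\chi$ is continuous and convex on $[0,\infty)$, and it decreases to zero.

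By Pólya's criterion, $\chi(r)=\int\cos(sr)\,d\mu(s)$ for a finite positive measure $\mu$. Hence
$$
\kappa(r):=\frac1r\int_0^r\chi=\int\frac{\sin sr}{sr}\,d\mu(s).
$$
This is a positive definite radial function on $\mathbb R^3$, because each integrand is the characteristic function of a uniform measure on a sphere.

Since $\int_0^1\chi=1-e^{-\beta}$, we have $\kappa(r)=1-e^{-\beta/r}$ for $r\ge1$. Also $\kappa(0)=1-(1-\beta)e^{-\beta}\le1$. Thus
$$
\mathbf 1\mathbf 1^{\mathsf T}-M=\big(\kappa(|x_i-x_j|)\big)_{ij}+(1-\kappa(0))\,\mathrm{Id}\succeq0,
$$
which proves the claim. ∎

### Proof of Theorem 2

Cryan, Guo and Mousa (2021) prove that the heat-bath chain of a strongly log-concave distribution on $n$-sets has $\varepsilon$-mixing time at most
$$
n\big(\log\log\pi_{\min}^{-1}+\log(1/2\varepsilon^2)\big)
$$
from any start, where $\pi_{\min}$ is the smallest positive probability. By Lemma 5 and (S2), $T=\widetilde O(n)$ steps suffice. Generate $S_0$ by Theorem 1(ii) and simulate these steps by Theorem 1(i). ∎

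## S3. Proof of Theorem 3

Constants $c,C>0$ may depend on $\beta$ and $V$, and $n$ is large. Put $r=n^{-1/2}$. Call $f$ *admissible* if $f=|P|^\beta e^{-nV}$ for a nonzero polynomial $P$ of degree less than $n$.

### S3.1. Local estimates

The maximum principle gives $|P(z)|\le|z|^n\max_{|\zeta|=1}|P(\zeta)|$ for $|z|\ge1$. By Assumption 2, there are $R_0\ge2$ and $\alpha>0$ such that every admissible $f$ satisfies
$$
f(z)\le e^{-2n}|z|^{-\alpha n}\max_{|\zeta|=1}f(\zeta)\qquad(|z|\ge R_0).\tag{S3}
$$
Let $\Omega$ be the centered square of side $2R_0+2$.

Every real affine function on $\mathbb C$ is the real part of a holomorphic one. Taylor expansion of $V$ therefore shows that on each disc $B(z,3r)$ with $z\in\Omega$,
$$
f=|F|^\beta e^{\psi},\qquad|\psi|\le C,\qquad|\nabla\psi|\le C/r,\tag{S4}
$$
where $F$ is entire and has the same zeros as $P$.

Fix $z\in\Omega$ and put $k_z(\zeta)=(1+|\zeta-z|/r)^{-3}$. Let $f^\star$ be the maximum of $fk_z$, attained at $z^\star$. Since $k_z\ge cn^{-3/2}$ on the unit circle, (S3) forces $|z^\star|<R_0$.

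On $B(z^\star,r)$, the weight $k_z$ is within a factor $8$ of $k_z(z^\star)$, so $f\le8f(z^\star)$ there. Applying (S4) at $z^\star$ gives $|F|\le C|F(z^\star)|$ on this disc. By Cauchy's estimate, $|F|\ge|F(z^\star)|/2$ on $B(z^\star,c_0r)$ for a constant $c_0\in(0,1]$. Hence
$$
fk_z\ge cf^\star\quad\text{on }B(z^\star,c_0r)\subset\Omega.\tag{S5}
$$
The same argument with $k_z$ replaced by $1$ gives
$$
\int f\ge(c/n)\sup f.\tag{S6}
$$
Finally, $f\le64f^\star$ on $B(z,3r)$. Suppose that $P$ has $u$ zeros within distance $r$ of $z$. Jensen's formula, applied to the function $F$ of (S4) at $z$, gives $|F(z)|\le3^{-u}\sup_{B(z,3r)}|F|$. Therefore
$$
e^{\beta u}f(z)\le Cf^\star.\tag{S7}
$$

### S3.2. Discretization

Divide $\Omega$ into $n_1=\Theta(n)$ equal square *boxes*, with side between $c_0r/4$ and $c_0r/2$. Divide all boxes into equal square *pixels* of diameter $h\le r$. Let $\Lambda$ be the set of pixel centers and $M=|\Lambda|$. Let $f^\#$ vanish outside $\Omega$, and on each pixel let it equal the value of $f$ at the center.

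By (S4) and Cauchy's estimate, $|f-f^\#|\le C(h/r)^{\min(\beta,1)}\sup f$ on $\Omega$. Combining this with (S3) and (S6),
$$
\int|f-f^\#|\le\vartheta\int f,\qquad\vartheta=Cn\big(e^{-2n}+(h/r)^{\min(\beta,1)}\big).
$$
Since $\varepsilon\ge e^{-n}$, we can ensure $n\vartheta\le\varepsilon/8$ with $M=(n/\varepsilon)^{O(1)}$.

Apply the operation $\#$ to the coordinates of (4.1) one at a time. With the other coordinates fixed, the function being modified is admissible or zero. The total relative $L^1$ error is thus at most $(1+\vartheta)^n-1\le\varepsilon/4$, and this also bounds the total variation error after normalization.

Let $\pi$ be the Coulomb gas on $\Lambda$ with fields $nV$. The modified density is obtained by drawing from $\pi$, ordering the points at random, and moving each one uniformly within its pixel. It remains to sample $\pi$ to within $\varepsilon/2$.

### S3.3. Inclusion probabilities

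For $X\subset\Lambda$, let $\pi_X$ be $\pi$ conditioned on $S\subset X$. This is the Coulomb gas on $X$. Call a set $X$ of size $t$ *good* if every box contains at least $t/(4n_1)$ of its points. We claim that, for good $X$,
$$
p_z:=\pi_X(z\in S)\le Kn/t\quad\text{for all }z\in X,\qquad K=C\log n.\tag{S8}
$$

The disc in (S5) contains a box. So (S5) and (S7) give, for every admissible $f$,
$$
e^{\beta u}f(z)\le C\frac nt\sum_{x\in X}f(x)k_z(x).
$$
For an $(n-1)$-set $I\subset X$, consider the function equal to $\pi_X(I\cup\{x\})$ for $x\in X\setminus I$ and to zero on $I$. It is the restriction of an admissible function whose zeros are the points of $I$. Apply the inequality to it and sum over $I$. This yields
$$
\mathrm E\big[1\{z\in S\}e^{\beta u_S(z)}\big]\le C\frac nt\sum_{x\in X}p_xk_z(x),\tag{S9}
$$
where $u_S(z)$ counts the other points of $S$ within distance $r$ of $z$.

The sum on the right is at most $n$. Summing (S9) over $z\in X$ gives $\mathrm E\sum_{z\in S}e^{\beta u_S(z)}\le Cn^2$. By Jensen's inequality, $\mathrm E\max_{z\in S}u_S(z)\le C\log n$.

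Boxes have diameter less than $r$, so each box holds at most $C\log n$ particles in expectation. The maxima of $k_z$ over the boxes have a bounded sum. Hence $\sum_xp_xk_z(x)\le C\log n$, and a second use of (S9) proves (S8).

### S3.4. The outer chain

Take $m=\lceil C_1n\log(n/\varepsilon)\rceil$ for a large constant $C_1$, so that $m\ge e^2Kn\ge2n$. If $M\le m$, Theorem 2 applies directly. Otherwise, one step of the outer chain adds $m-n$ uniformly chosen new points of $\Lambda$ to $S$, obtaining $X$, and then draws from $\pi_X$. The entropy argument below is adapted from Anari, Liu and Vuong (2022).

We use entropic independence (Anari, Jain, Koehler, Pham and Vuong, 2022). It states that if $\mu$ is strongly log-concave on $n$-sets with inclusion probabilities $p_z$, and $\nu$ is any law on $n$-sets with inclusion probabilities $q_z$, then
$$
\sum_z\Phi(q_z,p_z)\le\mathrm{KL}(\nu\|\mu),\qquad\Phi(q,p)=q\log(q/p)-q+p.\tag{S10}
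$$
We also need that, for $0<p\le e^{-2}$ and $0\le q\le1$,
$$
\Phi(1-q,1-p)\le2(q-p)^2\le\frac{4\,\Phi(q,p)}{\log(1/p)}.\tag{S11}
$$
The first inequality follows from $\log x\le x-1$. The second follows from Taylor's formula:
$$
\Phi(q,p)=(q-p)^2\int_0^1\frac{(1-s)\,ds}{p+s(q-p)}\ge(q-p)^2\int_0^1\frac{(1-s)\,ds}{p+s}\ge(q-p)^2\big(\log(1/p)-1\big).
$$

Let $S$ have an arbitrary law $\nu$. Build $S=X_n\subset X_{n+1}\subset\dots\subset X_M=\Lambda$ by adding one uniform new point at a time. Given $X_t=X$, the law of $S$ is $\nu_X$, meaning $\nu$ conditioned on $S\subset X$.

Let $\mathcal D_t$ be the relative entropy of the law of $X_t$ with respect to its law when $S\sim\pi$. The chain rule gives
$$
\mathcal C_t:=\mathcal D_n-\mathcal D_t=\mathrm E\,\mathrm{KL}(\nu_{X_t}\|\pi_{X_t}),\qquad\mathcal C_M=\mathcal D_n .
$$
Given $X_t=X$ and $S$, the last point added is uniform on $X\setminus S$. Let $q_z$ and $p_z$ be the inclusion probabilities of $\nu_X$ and $\pi_X$. A second use of the chain rule gives
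$$
\mathcal C_t-\mathcal C_{t-1}=\mathrm E\Big[\frac1{t-n}\sum_{z\in X_t}\Phi(1-q_z,1-p_z)\Big].\tag{S12}
$$

Let $t>m$. By data processing, the expression in brackets is always at most $\mathrm{KL}(\nu_{X_t}\|\pi_{X_t})$. This is at most $\Gamma:=\log\pi_{\min}^{-1}$, and $\Gamma\le(n/\varepsilon)^{O(1)}$ by (S2). If $X_t$ is good, then (S8), (S10), (S11) and Lemma 5 give the better bound
$$
\theta_t\,\mathrm{KL}(\nu_{X_t}\|\pi_{X_t}),\qquad\theta_t=\frac8{t\log(t/Kn)}\le\frac12 .
$$

Whatever $S$ is, $X_t$ can be coupled to contain a uniform $(t-n)$-subset of $\Lambda$. The Chernoff bound for sampling without replacement shows that $X_t$ fails to be good with probability at most $n_1e^{-m/(16n_1)}$. With $\xi=\Gamma n_1e^{-m/(16n_1)}$, equation (S12) gives $\mathcal C_{t-1}\ge(1-\theta_t)\mathcal C_t-\xi$. Moreover,
$$
\prod_{t=m+1}^M(1-\theta_t)\ge\exp\Big(-16\int_m^M\frac{dt}{t\log(t/Kn)}\Big)\ge(\log M)^{-16}.
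$$
It follows that
$$
\mathcal D_m\le\big(1-(\log M)^{-16}\big)\,\mathrm{KL}(\nu\|\pi)+M\xi .
$$
By data processing, $\mathcal D_m$ bounds the relative entropy with respect to $\pi$ after one outer step.

For $C_1$ large, $M\xi(\log M)^{16}\le\varepsilon^2/16$. Hence $\log^{O(1)}(n/\varepsilon)$ steps from any start bring the relative entropy below $\varepsilon^2/8$. By Pinsker's inequality the total variation distance is then at most $\varepsilon/4$.

Implement each step by Theorem 2, dividing a further error $\varepsilon/4$ equally among the steps. After rescaling, each call has $m$ sites, $\Delta=O(\sqrt M)$ and $W=O(n)$. The grid $\Lambda$ is never listed, and the total expected time is $O(n\log^{O(1)}(n/\varepsilon))$. ∎

## S4. Proof of Theorem 4

Define the *gain* of a polynomial $p$ of degree less than $n$ as
$$
\|b\|^2-\|b-y(p)\|^2=\|\Pi b\|^2-\|\Pi b-y(p)\|^2 .
$$
We construct a recursive procedure whose expected gain is at least $\frac12\|\Pi b\|^2$. Applying it $\lceil\log_2(1/\varepsilon)\rceil$ times to successive residuals, and adding the outputs, then proves the theorem.

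Let $N_0$ be the original number of nodes, which we may assume is large. Fix $K=\lceil\exp\sqrt{\log N_0\log\log N_0}\,\rceil$. Problems with $N\le K$ nodes are solved directly. For $N>K$, the procedure performs $24K$ rounds, each applied to the current residual. Sections S4.1–S4.3 describe one round, with the residual again denoted by $b$.

Forming a polynomial from its roots takes $O(N\log^2N)$ operations. So do multiplying by a Vandermonde matrix or its transpose, and solving the corresponding square systems (Pan, 2001).

### S4.1. Reducing the degree

Let $Y$ be an $N\times n$ matrix with orthonormal columns and $YY^*=\Pi$. It is used only in the analysis. By the Vandermonde formula, the distribution $\pi(S)=|\det Y_S|^2$ is the planar gas with $\beta=2$ and $v_i=-2\log|w_i|$. It is determinantal, with $\pi(I\subset S)=\det(Y_IY_I^*)$. When $n=N$, sampling it is trivial.

Put $k=\lceil n/K\rceil$. Draw $S$ by Theorem 2 with error $1/(2K)$, and let $I$ be a uniform $(n-k)$-subset of $S$. Let $\Pi_I$ project onto the vectors $y(p)$ that vanish on $I$.

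For a unit vector $\xi\in\mathbb C^n$, the matrix determinant lemma gives
$$
\det(Y_IY_I^*)\,\|\Pi_IY\xi\|^2=\det\big(Y_I(\mathrm{Id}-\xi\xi^*)Y_I^*\big).
$$
Summed over all $(n-k)$-sets $I$, the right side is the sum of the principal minors of that order of a projection of rank $n-1$. This sum is $\binom{n-1}{n-k}$.

Under exact sampling, $I$ has probability $\det(Y_IY_I^*)/\binom nk$, so $\mathrm E\|\Pi_IY\xi\|^2=k/n\ge1/K$. Allowing for the sampling error and using $\Pi_I=\Pi_I\Pi$, we obtain
$$
\mathrm E\|\Pi_Ib\|^2\ge\frac1{2K}\|\Pi b\|^2.\tag{S13}
$$

Let $P_I(z)=\prod_{j\in I}(z-z_j)$. Projection by $\Pi_I$ is a problem of the original form on the nodes outside $I$, with degree less than $k$ and multipliers $w_i'=w_iP_I(z_i)$. Let $Y'$ be an orthonormal basis matrix for this problem, extended by zero rows on $I$. Put $\zeta=Y'^*b$, so that $\|\zeta\|=\|\Pi_Ib\|$.

### S4.2. Reducing the number of nodes

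The squared row norms $\tau_i$ of $Y'$ are the inclusion probabilities of the gas attached to the reduced problem. Draw $\lceil CK\log N\rceil$ independent samples from that gas, each with error $1/(2K)$. Let $f_i$ be the fraction of samples that contain $i$, and set $\hat\tau_i=4f_i+1/K$ for $i\notin I$. Then
$$
\sum_i\hat\tau_i\le4k+N/K\le9N/K .
$$
If $\tau_i>1/K$, each sample contains $i$ with probability at least $\tau_i/2$. For $C$ large, Chernoff's bound and a union bound show that $\hat\tau_i\ge\tau_i$ for all $i$ with probability at least $3/4$.

Now draw $m=\lceil C(N/K)\log N\rceil$ independent indices with probabilities $\rho_i\propto\hat\tau_i$. Let $Z$ be diagonal, with $Z_{ii}$ equal to the number of draws of $i$ divided by $m\rho_i$.

We use the matrix Chernoff bound (Tropp, 2012). If a sum of independent positive semidefinite $k\times k$ matrices has mean $\mathrm{Id}$ and each term has norm at most $s$, then its spectrum lies in $[\frac12,\frac32]$ except with probability $2ke^{-1/(12s)}$. When $\hat\tau\ge\tau$, we may take $s=9N/(Km)$. So, for $C$ large and for every $I$, with probability at least $1/2$,
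$$
\tfrac12\mathrm{Id}\preceq B:=Y'^*ZY'\preceq\tfrac32\mathrm{Id}.\tag{S14}
$$

### S4.3. The recursive call

If fewer than $k$ distinct nodes were drawn, then (S14) fails and the round returns $0$. Otherwise, compute a vector $b'$ supported on $k$ of the drawn nodes such that
$$
\sum_i\overline{w_i'z_i^j}\,b_i'=\sum_{i\notin I}\overline{w_i'z_i^j}\,b_i\qquad(0\le j<k).
$$
This takes one transposed Vandermonde product and one transposed solve, and it ensures $Y'^*b'=\zeta$.

Call the procedure on the drawn nodes, with degree less than $k$, multipliers $Z_{ii}^{1/2}w_i'$ and data $Z_{ii}^{-1/2}b_i'$. Let $q$ be its output. The round returns $P_Iq/2$ if this polynomial has positive gain, and $0$ otherwise.

Define $x$ by $Y'x=y(P_Iq)$. The gain of $q$ in the small problem is $2\,\mathrm{Re}\,\zeta^*x-x^*Bx$. Under (S14), the maximum of this expression is $\zeta^*B^{-1}\zeta\ge\frac23\|\zeta\|^2$. By induction on the number of nodes, its expectation is at least $\frac13\|\zeta\|^2$.

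Still under (S14), the gain of $P_Iq/2$ in the large problem is
$$
\mathrm{Re}\,\zeta^*x-\tfrac14\|x\|^2\ge\tfrac12\big(2\,\mathrm{Re}\,\zeta^*x-x^*Bx\big).
$$
The gain of a round is never negative, and (S14) holds with probability at least $1/2$. Given $I$, the expected gain is therefore at least $\|\zeta\|^2/12$. By (S13), it is at least $\|\Pi b\|^2/(24K)$ overall.

After $24K$ rounds, the expected squared norm of the projected residual is at most $e^{-1}$ times its initial value. The procedure thus has the required gain.

### S4.4. Computational cost

A call on $N$ nodes makes at most $24K$ recursive calls. Each has at most $2C(N/K)\log N_0\le N/\sqrt K$ nodes. The depth is therefore at most
$$
2\log N_0/\log K=O\big(\sqrt{\log N_0/\log\log N_0}\big),
$$
and the calls at depth $j$ have total size at most $(48C\log N_0)^jN_0$.

The spread of the nodes never increases. For $i\notin I$ we have $1\le|P_I(z_i)|\le\Delta^N$, and the nonzero entries of $Z$ lie in $[1/m,9N]$. Each level thus adds $O(N_0\log2\Delta)$ to $W$, so the logarithmic factors in Theorem 2 keep the same order throughout the recursion.

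Outside its recursive calls, a call on $N$ nodes uses $O(K^2\log N)$ samples and $O(K)$ fast polynomial operations. Its expected cost is $\widetilde O(K^2N)$, and this also bounds the $O(N^3)$ cost of a direct solve when $N\le K$. Summing over the depths gives
$$
\widetilde O(K^2N_0)\,(48C\log N_0)^{O(\sqrt{\log N_0/\log\log N_0})}
=N_0\,e^{O(\sqrt{\log N_0\log\log N_0})}\log^{O(1)}\!\big(2\Delta(W+2)\big).\qquad∎
$$
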